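\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{\mathscr D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{\scshape Absence of Continuous Symmetry Breaking\\ in One-Dimensional Ground States\\ at Almost Every Chemical Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Zero-point fluctuations are expected to prevent the ground states of one-dimensional quantum systems from breaking a continuous symmetry. However, there are counterexamples, and the known general theorems assume a bound on a response function. We remove this assumption: in every translation-invariant finite-range quantum spin chain with a conserved $U(1)$ charge, no ground state has charged long-range order at almost every value of the chemical potential. The exceptional null set cannot be omitted. We also prove that the ground states of the Bose--Hubbard chain do not exhibit Bose--Einstein condensation, at arbitrary repulsion and for almost every chemical potential.
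\end{abstract}

\section{Introduction}

A continuous symmetry cannot be broken if the Goldstone modes accompanying the breaking would fluctuate too strongly at long wavelengths. For thermal states in one and two dimensions, this infrared divergence is the content of the Hohenberg--Mermin--Wagner theorem \cite{H67,MW66}. At zero temperature only the zero-point motion is left. It diverges in one space dimension, and there only logarithmically. Coleman \cite{C73} turned this observation into a theorem on relativistic quantum fields. For spin chains and lattice gases the same conclusion is in constant use, for example in the theory of Luttinger liquids \cite{H81}. As a statement about all Hamiltonians it is false, as the Heisenberg ferromagnet shows.

This article is concerned with the problem of proving a zero-temperature version of Coleman's theorem for general quantum chains. The expected behavior has been established in solvable models, starting with Lenard's work on impenetrable bosons \cite{L64}, and for weakly interacting fermions by renormalization group methods \cite{BFM14}. A non-perturbative argument was found by Pitaevskii and Stringari \cite{PS91}, who excluded order in one dimension provided that the static response of the charge stays bounded at small wave numbers. Shastry \cite{S92} treated the Heisenberg antiferromagnet, where such a bound follows from reflection positivity. Momoi \cite{M96} proved a theorem for general lattice systems, in which a finite susceptibility is again a hypothesis. That some hypothesis is needed even beyond ferromagnets has become clear only recently. Watanabe, Katsura and Lee \cite{WKL24} constructed frustration-free chains which break a $U(1)$ symmetry although the order parameter is not conserved, and Nahum \cite{N25} argued that this also happens at critical points reached by tuning a single parameter. To our knowledge, no theorem has excluded that such order persists throughout a phase.

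We prove that it cannot. For an arbitrary translation-invariant finite-range chain with a conserved charge, order can only occur on a Lebesgue null set of chemical potentials. We need no smallness, positivity or integrability of the interaction and no assumption on response functions. The result covers all ground states, all boundary conditions and all spatial patterns of the order parameter, and it comes with a rate. It has a version without translation invariance and extends to the Bose--Hubbard chain.

The idea of the proof comes from the infrared problem of a particle coupled to a massless field. Hasler, Hinrichs and Siebert \cite{HHS24}, building on \cite{HS22}, constructed dressed one-particle states of the Nelson model at arbitrary coupling. The infrared estimate needed there amounts to a bound on the second derivative of the ground state energy with respect to the total momentum. They obtain it for almost all momenta from convexity and Alexandrov's theorem, which replaces perturbation theory. We let the chemical potential play the role of the total momentum. In contrast to \cite{HHS24}, the second derivative does not directly control the relevant quantity. It describes the response to a strictly uniform field, whereas the arguments of \cite{PS91,S92,M96} need the response to a slowly varying one. We avoid the latter altogether. In an ordered state, the order parameter averaged over a time $\tau$ generates a transformation which changes the charge density uniformly. Convexity bounds the energy cost of this transformation from below. The finite speed of propagation bounds it from above, by the spectral weight of a local observable at frequency $1/\tau$. Hence each frequency scale carries a fixed amount of weight, which is impossible.

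The summation over scales is the mechanism of \cite{PS91}. Trial states built from the order parameter are familiar from \cite{KT94}, and time averages have long been combined with propagation bounds \cite{LPW81,HK06}. Our rate is logarithmic, and we do not prove the power law decay which is expected at typical chemical potentials. We also do not treat particles in the continuum.

\subsection*{Structure and Notation}

The material is arranged as follows.
\begin{itemize}
\item[-] Section \ref{sec:results} introduces the models and states the main results, Theorems \ref{thm:main} and \ref{thm:BH}, along with two complements.
\item[-] Section \ref{sec:bog} converts a second-order bound on the ground state energy into an inequality of Bogoliubov type.
\item[-] Section \ref{sec:soft} applies this inequality on all frequency scales. It contains the central estimate, Theorem \ref{thm:finite}.
\item[-] Section \ref{sec:BH} reduces the Bose--Hubbard chain to a spin chain.
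\item[-] The appendices recall standard facts on concave functions and on locality.
\end{itemize}
The following conventions are in force.
\begin{itemize}
\item[-] We write $\Lambda_L=\{1,\dots,L\}^d$ and $Q_R(x)=\{y\in\Z^d:|y-x|_\infty\le R\}$.
\item[-] A \emph{pattern} is a function $g:\Z^d\to\mathbb C$ with $|g_x|\le1$ for all $x$.
\item[-] The letters $c,C$ denote positive constants whose values may change. They never depend on the size of the system, the state or the pattern.
\end{itemize}

\section{Main Results}\label{sec:results}

We first recall the framework of quantum spin systems and define the Bose--Hubbard chain. The results follow in Section \ref{sec:statements}.

\subsection{Quantum Spin Systems}

Each site $x\in\Z^d$ carries a copy of a fixed finite-dimensional Hilbert space. We refer to \cite{BR97} for the quasi-local algebra and its dynamics. A model is given by local charges $q_x$ and interaction terms $h_x$, subject to the following hypotheses.
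\begin{enumerate}[label=(H\arabic*)]
\item $q_x$ is the copy at site $x$ of a selfadjoint matrix with integer eigenvalues. For a local operator $B$ we write $[N,B]=\sum_x[q_x,B]$.
\item There is an integer $r\ge1$ such that $h_x$ is selfadjoint and supported in $Q_r(x)$. Moreover, $\sup_x\|h_x\|<\infty$ and $[N,h_x]=0$.
\item $h_x$ is the translate of $h_0$ by $x$.
\end{enumerate}
Let $\Lambda_L^\circ=\{x:Q_r(x)\subset\Lambda_L\}$. The Hamiltonian at chemical potential $\mu\in\R$ and its ground state energy are
\[
H_L(\mu)=\sum_{x\in\Lambda_L^\circ}h_x-\mu\sum_{x\in\Lambda_L}q_x,\qquad E_L(\mu)=\inf\sigma(H_L(\mu)).
\]
For spins, $\mu$ is a magnetic field along the symmetry axis. Assume (H3). Decomposing a large cube into copies of $\Lambda_L$ shows that $e(\mu)=\lim_{L\to\infty}L^{-d}E_L(\mu)$ exists and that
\begin{equation}\label{eq:tdl}
|E_L(\mu)-L^de(\mu)|\le CL^{d-1},
\end{equation}
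with $C$ independent of $\mu$.

A state $\omega$ of the infinite system is a \emph{ground state} if $\lim_L\omega(B^*[H_L(\mu),B])\ge0$ for all local $B$, where the cubes are centered so as to exhaust $\Z^d$. In its GNS representation, with cyclic vector $\Omega$, the dynamics is generated by an operator $K\ge0$ with $K\Omega=0$. Its energy cannot be lowered by changing it in a finite region, so
\begin{equation}\label{eq:gs}
\omega(H_L(\mu))\le E_L(\mu)+CL^{d-1}.
\end{equation}
For these two facts see \cite[Proposition 5.3.19, Theorem 6.2.52]{BR97}.

An \emph{order parameter} is a bounded family $(A_x)_{x\in\Z^d}$ such that $A_x$ is supported in $Q_r(x)$ and $[N,A_x]=\nu A_x$ for a fixed integer $\nu\ne0$. The condition on the support is no restriction, because enlarging $r$ only changes boundary terms. Given a pattern $g$, we set
\[
\cO_L(g)=L^{-d}\sum_{x\in\Lambda_L^\circ}g_xA_x .
\]
The choice $g_x=\e^{\ii k\cdot x}$ tests for order at wave number $k$.

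\subsection{The Bose--Hubbard Chain}

Let $a_x$, $x=1,\dots,L$, be the annihilation operators on the bosonic Fock space over $\mathbb C^L$, and let $n_x=a_x^*a_x$. For $J\in\R$ and $U>0$, the open Bose--Hubbard chain is
\begin{equation}\label{eq:BH}
H_L(\mu)=-J\sum_{x=1}^{L-1}(a_x^*a_{x+1}+a_{x+1}^*a_x)+\sum_{x=1}^L\Big(\frac U2n_x(n_x-1)-\mu n_x\Big).
\end{equation}
The periodic chain $H_L^{\rm per}(\mu)$ contains in addition the bond between $L$ and $1$. We define $E_L(\mu)$ and $e(\mu)$ from the open chain as above. The limit exists by Lemma \ref{lem:BHenergy}.

\subsection{Main Results}\label{sec:statements}

Our results hold on the set
\[
\sD=\big\{\mu\in\R:\ e(\mu+u)=e(\mu)-\rho u+O(u^2)\text{ as }u\to0,\text{ for some }\rho\in\R\big\}.
\]
Here $\rho$ is the charge density, and the condition says that the thermodynamic compressibility is bounded at $\mu$.

\begin{lem}\label{lem:D}
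For a spin system satisfying (H1)--(H3), and for the Bose--Hubbard chain, $\R\setminus\sD$ has Lebesgue measure zero. For each $\mu\in\sD$ there is $\chi\ge1$ such that
\begin{equation}\label{eq:parabola}
e(\mu+u)\ge e(\mu)-\rho u-\tfrac\chi2u^2\qquad\text{for all }u\in\R.
\end{equation}
\end{lem}
\begin{proof}
The function $e$ is concave, since $E_L$ is an infimum of affine functions. It satisfies $e(\mu)\ge-C(1+\mu^2)$. This is clear for spins, and for bosons it follows from $U>0$. Now apply Lemma \ref{lem:concave}(i).
\end{proof}

Our first main result is the absence of order in spin chains.

\begin{thm}\label{thm:main}
Let $d=1$, assume (H1)--(H3), and let $\mu\in\sD$. For every order parameter there is $C$ such that, for all $L\ge2$, all patterns $g$ and all states $\omega$ with $\omega(H_L(\mu))\le E_L(\mu)+\sqrt L$,
\begin{equation}\label{eq:main}
\omega\big(\cO_L(g)^*\cO_L(g)\big)\le\frac C{\log L}.
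\end{equation}
In particular, \eqref{eq:main} holds for all ground states of the infinite chain. Every periodic ground state is invariant under the $U(1)$ symmetry.
\end{thm}

\begin{rem}
The theorem is false with $\R$ in place of $\sD$. At $\mu=0$ the Heisenberg ferromagnet has translation-invariant ground states which are polarized perpendicular to the symmetry axis. Decoupled ferromagnets in different fields realize any prescribed finite set of exceptional points. Less obvious examples are given in \cite{WKL24}. At a prescribed value of $\mu$, such as a point of particle-hole symmetry, the theorem gives a criterion: order forces $\mu\notin\sD$.
\end{rem}

\begin{rem}
The energy condition allows for arbitrary bounded boundary terms, including periodic ones. Ladders are chains with a larger local Hilbert space. The Jordan--Wigner transformation maps even local fermionic operators to local spin operators. Hence the theorem also excludes superconducting long-range order in Hubbard chains and ladders, for any interaction strength and almost every $\mu$.
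\end{rem}

\begin{proof}
It suffices to consider large $L$. We apply Theorem \ref{thm:finite} with $k_x=-\mu q_x$, with $h_x$ and $A_x$ replaced by zero for $x\notin\Lambda_L^\circ$, and with a fixed $M$ which is large enough for (F1). Let $E_0=Le(\mu)$, $N_0=L\rho$ and $\eps=2L^{-1/2}$. By \eqref{eq:tdl} and \eqref{eq:parabola},
\[
H_L(\mu)-u\sum_xq_x=H_L(\mu+u)\ge E_0-N_0u-\tfrac\chi2u^2L-C ,
\]
and $\omega(H_L(\mu))\le E_0+\eps L$. This is (F2), and (F3) holds with $\cB=2M^2$. Thus \eqref{eq:main} follows. It applies to ground states of the infinite chain by \eqref{eq:gs}.

Let $\omega$ be a ground state of period $p$, and let $B$ be local with $[N,B]=\nu B$, $\nu\ne0$. Take for $A_x$ the translates of $B$ and for $g$ the indicator function of $p\Z$. Then $\omega(\cO_L(g))\to\omega(B)/p$, so $\omega(B)=0$ by \eqref{eq:main}. Every local operator is a finite sum of operators of definite charge. Hence $\omega$ is invariant.
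\end{proof}

Without translation invariance, which includes disordered and quasi-periodic chains, the conclusion holds in measure.

\begin{thm}\label{thm:inhom}
Let $d=1$, assume (H1) and (H2), and fix an order parameter and a bounded interval $I$. There is $C$ with the following property. For all $L\ge2$ and $\chi\ge1$, and for all $\mu\in I$ outside a set of measure at most $C/\chi$,
\[
\omega\big(\cO_L(g)^*\cO_L(g)\big)\le\frac{C\chi}{\log L}
\]
for all patterns $g$ and all states with $\omega(H_L(\mu))\le E_L(\mu)+\sqrt L$.
\end{thm}
\begin{proof}
The function $E_L/L$ is concave and has Lipschitz constant at most $\|q_0\|$. By Lemma \ref{lem:concave}(ii), outside a set of measure $C/\chi$ there is $N_0$ with $E_L(\mu+u)\ge E_L(\mu)-N_0u-\frac\chi2u^2L$ for all $u$. We apply Theorem \ref{thm:finite} as before, now with $E_0=E_L(\mu)$ and one value of $M$ for all $\mu\in I$.
\end{proof}

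Our second main result concerns bosons.

\begin{thm}\label{thm:BH}
Let $J\in\R$, $U>0$ and $\mu\in\sD$. There is $C$ such that, for all $L\ge3$, all normalized ground states $\psi$ of the open or periodic Bose--Hubbard chain and all patterns $g$,
\begin{equation}\label{eq:noBEC}
\Big\|\frac1L\sum_{x=1}^Lg_xa_x\psi\Big\|^2\le\frac C{\log\log L}.
\end{equation}
The largest eigenvalue of the one-particle density matrix $\gamma_{xy}=\ip{a_y\psi,a_x\psi}$ is at most $CL/\sqrt{\log\log L}$. In particular, there is no Bose--Einstein condensation.
\end{thm}
\begin{proof}
The bound \eqref{eq:noBEC} is proved in Section \ref{sec:truncation}. Let $\gamma f=\kappa f$ with $\|f\|=1$. By Lemma \ref{lem:moments} we have $\kappa|f_x|^2\le\gamma_{xx}\le C_1$, so $g=(\kappa/C_1)^{1/2}\bar f$ is a pattern. For this pattern, the left side of \eqref{eq:noBEC} equals $\kappa^2/(C_1L^2)$.
\end{proof}

In higher dimensions order is possible, and the method shows that it comes with large transverse fluctuations.

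\begin{thm}\label{thm:highd}
Let $d\ge2$, assume (H1)--(H3), and let $\mu\in\sD$. Let $(A_x)$ be an order parameter consisting of the translates of $A_0$, and let $\omega$ be a translation-invariant ground state with $\omega(A_0)>0$. Then $\Psi_x=-\ii(A_x-A_x^*)$ satisfies $\omega(\Psi_x)=0$ and
\[
\liminf_{\ell\to\infty}\ \ell^{-d-1}\,\omega\Big(\Big(\sum_{x\in\Lambda_\ell}\Psi_x\Big)^2\Big)\ge c\,\omega(A_0)^2 .
\]
In particular, $\omega(\Psi_0\Psi_x)$ is not $o(|x|^{1-d})$ as $|x|\to\infty$.
\end{thm}

\begin{rem}
This corresponds to the $1/|k|$ singularity in the momentum distribution of a Bose condensate \cite{GN64}. A result of this type was proved in \cite{M96} under a hypothesis on the susceptibility. The proof of Theorem \ref{thm:highd} is given in Section \ref{sec:highd}.
\end{rem}

\section{Convexity and the Bogoliubov Inequality}\label{sec:bog}

In this section and the next we work with a single finite system. We keep track of the size of its local terms, since it will grow with $L$ in the application to bosons. Unless stated otherwise, constants depend only on $d$ and $r$.

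Let $\Lambda=\Lambda_L$, $H=\sum_{x\in\Lambda}(k_x+h_x)$ and $N=\sum_{x\in\Lambda}q_x$, with selfadjoint $k_x,h_x,q_x$. Let $M,\chi\ge1$, $\eps>0$ and $E_0,N_0\in\R$. For $t>0$ we call a state $\omega$ \emph{$t$-low} if $\omega(H)\le E_0+t|\Lambda|$. We assume the following.
\begin{enumerate}[label=(F\arabic*)]
\item The operators $k_x$ and $q_x$ act on the site $x$, while $h_x$ and $A_x$ are supported in $Q_r(x)\cap\Lambda$. We have
\[
\|k_x\|\le M^2,\qquad\|h_x\|,\|q_x\|,\|A_x\|\le M,
\]
as well as $[N,k_x]=[N,h_x]=0$ and $[N,A_x]=\nu A_x$ for a fixed integer $\nu\ne0$.
\item An $\eps$-low state exists, and
\[
H-E_0\ge u(N-N_0)-\tfrac\chi2u^2|\Lambda|-\eps|\Lambda|\qquad\text{for all }u\in\R.
\]
\end{enumerate}
Note that (F2) remains true when $\eps$ is increased.

The next statement replaces the second-order perturbation formula used in \cite{HHS24}. That formula would be void here, because $N$ commutes with $H$. We compare with states of a different density instead.

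\begin{prop}\label{prop:bog}
Assume (F1) and (F2), and let $\omega$ be $\eps$-low. Let $R\ge r$ and $X=\sum_{x\in\Lambda}X_x$, where $X_x$ is selfadjoint, is supported in $Q_R(x)\cap\Lambda$ and satisfies $\|X_x\|\le2M$. Set
\[
S=\frac{\omega(\ii[N,X])}{|\Lambda|},\qquad D=\frac{\omega([X,[H,X]])}{|\Lambda|}.
\]
Then $S^2\le\chi\big(D+CM^3R^{2d}\sqrt\eps\big)$.
\end{prop}
\begin{proof}
Put $\beta=MR^d$. Let $B$ be supported in $Q_r(x)$ and let $j\le4$. Then $\mathrm{ad}_X^{j-1}B$ is supported in $Q_{7R}(x)$, so it commutes with all but $CR^d$ of the $X_y$. By induction, $\|\mathrm{ad}_X^jB\|\le C\beta^j\|B\|$. Hence
\[
|S|\le CM\beta,\qquad\|\mathrm{ad}_X^3N\|\le CM\beta^3|\Lambda|,\qquad\|\mathrm{ad}_X^4H\|\le CM^2\beta^4|\Lambda| .
\]
Let $\omega_s=\omega(\e^{-\ii sX}\,\cdot\,\e^{\ii sX})$ for $s\in\R$. We evaluate (F2) with the parameter $u$ in $\omega_s$ and with the parameter $-u$ in $\omega_{-s}$. The mean of the two inequalities reads
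\[
\frac{\omega_s(H)+\omega_{-s}(H)}2-E_0\ge u\,\frac{\omega_s(N)-\omega_{-s}(N)}2-\frac\chi2u^2|\Lambda|-\eps|\Lambda| .
\]
Expanding in $s$ and dividing by $|\Lambda|$, we obtain
\[
\eps+\frac{s^2}2D+Cs^4M^2\beta^4\ge usS-C|us^3|M\beta^3-\frac\chi2u^2-\eps .
\]
We choose $u=sS/\chi$. Since $\chi\ge1$ and $|S|\le CM\beta$, this gives
\[
\frac{S^2}\chi\le D+\frac{4\eps}{s^2}+Cs^2M^2\beta^4 .
\]
The choice $s^2=\sqrt\eps/(M\beta^2)$ proves the claim.
\end{proof}

\section{Analysis of the Soft Modes}\label{sec:soft}

In Section \ref{sec:averages} we construct one generator $X$ for each time scale. In Section \ref{sec:scales} we sum over these scales and bound the response to a symmetry-breaking field. Section \ref{sec:LRO} deduces the bound on long-range order, and Section \ref{sec:highd} treats higher dimensions.

\subsection{Local Time Averages}\label{sec:averages}

Assume (F1) and fix a pattern $g$. The longitudinal and transverse components of the order parameter are
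\[
\Phi_x=g_xA_x+\bar g_xA_x^*,\qquad\Psi_x=-\ii(g_xA_x-\bar g_xA_x^*).
\]
They are selfadjoint, have norm at most $2M$ and satisfy $\ii[N,\Psi_x]=\nu\Phi_x$. Let $\Phi=\sum_x\Phi_x$ and, for $0\le\lambda\le1$,
\[
H'=H-\lambda\Phi,\qquad K=H'-\inf\sigma(H').
\]
For $\tau\ge1$ we denote time averages with respect to $H'$ by
\[
\overline B=\frac1\tau\int_0^\tau\e^{\ii tH'}B\,\e^{-\ii tH'}\dd t .
\]
Let $R=\lceil C_0M\tau\rceil$, with $C_0$ as in Lemma \ref{lem:LR}. Let $H^x$ be the sum of those $k_y$ and $h_y$ for which $Q_r(y)\subset Q_R(x)$. Our generator is
\begin{equation}\label{eq:X}
X=\sum_xX_x,\qquad X_x=\frac1\tau\int_0^\tau\e^{\ii tH^x}\Psi_x\,\e^{-\ii tH^x}\dd t .
\end{equation}
It satisfies the assumptions of Proposition \ref{prop:bog}. Finally, let $F(y)=|\e^{\ii y}-1|^2/y$ for $y>0$, and $F(0)=0$.

\begin{lem}\label{lem:average}
There is $\delta\le CM(\e^{-\tau}+\lambda MR^d\tau)$ such that the following holds.
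\begin{enumerate}[label=\upshape(\roman*)]
\item $\|X_x-\overline\Psi_x\|\le\delta$ and $\|\ii[N,X_x]-\nu\overline\Phi_x\|\le|\nu|\delta$.
\item If $K\psi=0$, then $\tau\|K^{1/2}\overline B\psi\|^2=\ip{B\psi,F(\tau K)B\psi}$ for every operator $B$.
\item $\sum_{j\in\Z}F(2^jy)\le8$ for all $y\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Lemma \ref{lem:LR}, applied to $H'$, compares the dynamics of $H'$ with that of its restriction to $Q_R(x)$. This restriction differs from $H^x$ by at most $C\lambda MR^d$ in norm. By Duhamel's formula, the evolutions of $\Psi_x$ under $H'$ and under $H^x$ therefore differ by at most $\delta$ for $0\le t\le\tau$. The same is true for $\Phi_x$. Since $[N,H^x]=0$, the operator $\ii[N,X_x]$ is $\nu$ times the average of $\Phi_x$ under $H^x$. This proves (i).

Statement (ii) follows from $\overline B\psi=\tau^{-1}\int_0^\tau\e^{\ii tK}\dd t\,B\psi$ and the spectral theorem. For (iii), use $F(y)\le\min\{y,4/y\}$ and sum two geometric series.
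\end{proof}

\subsection{Summation over Scales}\label{sec:scales}

Let $d=1$ until the end of Section \ref{sec:LRO}. We add a third assumption, with a parameter $\cB\ge1$.
\begin{enumerate}[label=(F\arabic*),start=3]
\item Every $1$-low state satisfies $\sum_x\omega(A_x^*A_x+A_xA_x^*)\le\cB L$.
\end{enumerate}

\begin{prop}\label{prop:field}
There are $\eps_0\in(0,1)$ and $C_1\ge1$, depending only on $r$, with the following property. Assume (F1)--(F3) with $\eps\le\eps_0$ and $M\le\log(1/\eps)$. Set
\begin{equation}\label{eq:eta}
\lambda=\eps^{1/4},\qquad\eta^2=\frac{C_1\chi M\cB}{\log(1/\eps)} .
\end{equation}
Then, for every pattern,
\[
H-\lambda\Phi\ge E_0-\eps L-\lambda\eta L .
\]
\end{prop}
\begin{proof}
Let $\psi$ be a normalized ground state of $H'=H-\lambda\Phi$. Write $\ip B=\ip{\psi,B\psi}$ and $m=\ip\Phi/L$. By (F2) with $u=0$,
\[
\inf\sigma(H')=\ip H-\lambda mL\ge E_0-\eps L-\lambda mL .
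\]
Hence it suffices to prove $m^2\le\eta^2$. Since $\|\Phi\|\le2ML$ and an $\eps$-low state exists, $\psi$ is $\eps'$-low with
\[
\eps'=\eps+4\lambda M\le5M\eps^{1/4}.
\]
For small $\eps_0$ we have $\eps'\le1$, so (F3) gives
\begin{equation}\label{eq:weight}
\sum_x\|\Psi_x\psi\|^2\le2\cB L .
\end{equation}
We fix $\tau\in[\eps^{-1/128},\eps^{-1/64}]$ and apply Proposition \ref{prop:bog} to the operator \eqref{eq:X}, with $\eps'$ in place of $\eps$.

We first bound $S$ from below. The state $\psi$ is stationary under $H'$, so $\ip{\overline\Phi_x}=\ip{\Phi_x}$. Lemma \ref{lem:average}(i) gives $|S-\nu m|\le|\nu|\delta$. As $|\nu|\ge1$,
\begin{equation}\label{eq:signal}
m^2\le2S^2+2\delta^2 .
\end{equation}

Next we bound $D$ from above. Replacing $H$ by $K$ changes $D$ by at most
\[
\lambda\|[X,[\Phi,X]]\|/L\le C\lambda M^3R^2 .
\]
The operator $[X_x,[K,X_y]]$ vanishes if $|x-y|>2R+2r$. For the remaining pairs we use $K\psi=0$ and $K\ge0$ to get
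\begin{equation}\label{eq:CS}
\ip{[X_x,[K,X_y]]}=2\operatorname{Re}\ip{X_x\psi,KX_y\psi}\le\|K^{1/2}X_x\psi\|^2+\|K^{1/2}X_y\psi\|^2 .
\end{equation}
Let $\zeta_x=(X_x-\overline\Psi_x)\psi$. Then $\|\zeta_x\|\le\delta$ and
\[
\|K\zeta_x\|\le\|[H',X_x]\|+\|[H',\overline\Psi_x]\|\le CM^3R+4M/\tau\le CM^3R .
\]
By Lemma \ref{lem:average}(ii), it follows that
\[
\|K^{1/2}X_x\psi\|^2\le\frac2\tau\ip{\Psi_x\psi,F(\tau K)\Psi_x\psi}+C\delta M^3R .
\]
Each $x$ occurs in at most $CR$ contributing pairs, and $R\le CM\tau$. Therefore
\begin{equation}\label{eq:cost}
D\le CM\,W(\tau)+C(\delta+\lambda)M^3R^2,\qquad W(\tau)=\frac1L\sum_x\ip{\Psi_x\psi,F(\tau K)\Psi_x\psi}.
\end{equation}

Proposition \ref{prop:bog}, \eqref{eq:signal} and \eqref{eq:cost} together yield
\[
m^2\le C\chi\Big(MW(\tau)+\delta^2+(\delta+\lambda+\sqrt{\eps'})M^3R^2\Big).
\]
In our range of $\tau$ we have
\[
\delta\le CM^3\eps^{7/32},\qquad\sqrt{\eps'}\le CM\eps^{1/8},\qquad M^3R^2\le CM^5\eps^{-1/32}.
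\]
The error terms are thus bounded by $CM^8\eps^{3/32}$. Since $M\le\log(1/\eps)$, we arrive at
\begin{equation}\label{eq:onescale}
m^2\le C\chi\big(MW(\tau)+\eps^{1/16}\big).
\end{equation}

For small $\eps_0$, the range of $\tau$ contains at least $c\log(1/\eps)$ powers of two. Neither $\psi$ nor $K$ depends on $\tau$. Hence Lemma \ref{lem:average}(iii) and \eqref{eq:weight} give $\sum_jW(2^j)\le16\cB$. Averaging \eqref{eq:onescale} over these powers of two proves $m^2\le\eta^2$ for a suitable $C_1$.
\end{proof}

\begin{rem}
In the setting of Theorem \ref{thm:main}, we may take $\eps=\lambda^4$ for any small fixed $\lambda$ and then let $L\to\infty$. Thus a symmetry-breaking field of strength $\lambda$ lowers the energy density by at most $C\lambda/\sqrt{\log(1/\lambda)}$, whatever its pattern.
\end{rem}

\subsection{Absence of Long-Range Order}\label{sec:LRO}

Proposition \ref{prop:field} controls the mean of the order parameter. We now pass to its second moment.

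\begin{thm}\label{thm:finite}
Let $d=1$. Assume (F1)--(F3) with $L^{-1}\le\eps\le\eps_0$ and $M\le\log(1/\eps)$. Let $g$ be a pattern and $Z=L^{-1}\sum_xg_xA_x$. Then every $\eps$-low state satisfies
\[
\omega(Z^*Z)\le\frac{C\chi M\cB}{\log(1/\eps)},
\]
where $C$ depends only on $r$.
\end{thm}
\begin{proof}
Let $\lambda$ and $\eta$ be as in \eqref{eq:eta}, and put
\[
Y=\frac\Phi L=Z+Z^*,\qquad G=\frac{H-E_0+\eps L}{\lambda L}\ge0 .
\]
Proposition \ref{prop:field} for the patterns $g$ and $-g$ says that $\eta+G\mp Y\ge0$. Consequently,
\begin{align*}
0&\le(Y+\eta)(\eta+G-Y)(Y+\eta)+(Y-\eta)(\eta+G+Y)(Y-\eta)\\
&=-2\eta Y^2+2\eta^3+2\eta^2G+2YGY ,
\end{align*}
that is,
\begin{equation}\label{eq:square}
Y^2\le\eta^2+\eta G+\eta^{-1}YGY .
\end{equation}
We have $\omega(G)\le2\eps^{3/4}$. By (F2), $|E_0-\inf\sigma(H)|\le\eps L$, so $\|G\|\le CM^2/\lambda$. Hence
\[
\omega(G^2)\le\|G\|\,\omega(G)\le CM^2\eps^{1/2}.
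\]
Further, $\|Y\|\le2M$, and locality gives $\|[G,Y]\|\le CM^3/(\lambda L)\le CM^3\eps^{3/4}$. It follows that
\[
\omega(YGY)\le\|Y\|^2\omega(G^2)^{1/2}+\|Y\|\,\|[G,Y]\|\le CM^4\eps^{1/4}.
\]
Since $M$ and $\eta^{-2}$ are at most $\log(1/\eps)$, \eqref{eq:square} implies $\omega(Y^2)\le C\eta^2$. For the pattern $-\ii g$, the same bound holds for $Y'=-\ii(Z-Z^*)$. The claim follows from
\[
Z^*Z\le Z^*Z+ZZ^*=\tfrac12(Y^2+Y'^2).\qedhere
\]
\end{proof}

\subsection{Higher Dimensions}\label{sec:highd}

\begin{proof}[Proof of Theorem \ref{thm:highd}]
Here the constants may depend on the model, on $\mu$ and on $A_0$. We take $g=1$, $\lambda=0$ and a fixed $M$. Given a large integer $\ell$, we choose $\tau=\ell/(C_0M)$, so that $R=\ell$. We define $X_x$ by \eqref{eq:X} for all $x\in\Z^d$. Lemma \ref{lem:LR} is uniform in the volume. Hence Lemma \ref{lem:average} holds for the infinite system, with the GNS generator $K$, the vector $\psi=\Omega$ and $\delta\le C\e^{-\tau}$.

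By \eqref{eq:tdl}, \eqref{eq:gs} and \eqref{eq:parabola}, the system in $\Lambda_L$ satisfies (F2) with $\eps=C/L$, and $\omega$ is $\eps$-low. We apply Proposition \ref{prop:bog} to the sum of those $X_x$ for which $Q_{R+2r}(x)\subset\Lambda_L$, and let $L\to\infty$ at fixed $\ell$. Since $\omega(\Phi_x)=2\omega(A_0)$, we find for large $\ell$
\begin{equation}\label{eq:highd}
\big(2\omega(A_0)-\delta\big)^2\le\chi D,\qquad D=\sum_y\omega([X_0,[K,X_y]]).
\end{equation}
For $z\in\Z^d$, let $X^z$ be the sum of the $X_x$ over $x\in\Lambda_\ell+\ell z$. Let $\Psi^0=\sum_{x\in\Lambda_\ell}\Psi_x$. By translation invariance,
\[
D=\ell^{-d}\sum_z\omega([X^0,[K,X^z]]),
\]
and at most $C$ terms are non-zero. As in \eqref{eq:CS}, each of them is at most $2\|K^{1/2}X^0\Omega\|^2$. The vector $\zeta=(X^0-\overline{\Psi^0})\Omega$ satisfies $\|\zeta\|\le\ell^d\delta$ and $\|K\zeta\|\le C\ell^{2d}$. Since $F\le2$, Lemma \ref{lem:average}(ii) gives
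\[
D\le C\ell^{-d-1}\omega\big((\Psi^0)^2\big)+C\ell^{2d}\e^{-\tau}.
\]
Together with \eqref{eq:highd}, this proves the lower bound. If $\omega(\Psi_0\Psi_x)$ were $o(|x|^{1-d})$, then $\omega((\Psi^0)^2)$ would be $o(\ell^{d+1})$.
\end{proof}

\section{The Bose--Hubbard Chain}\label{sec:BH}

In this section we prove \eqref{eq:noBEC}. As in work on the propagation of bosons, for example \cite{KS21}, we cut off the occupation numbers. Theorem \ref{thm:finite} is useful only if the cutoff is $o(\log L)$, so we need tails which decay faster than exponentially. Constants may now depend on $J$, $U$ and $\mu$.

\subsection{Bounds on Occupation Numbers}

Let $N=\sum_xn_x$. Both Hamiltonians commute with $N$ and are bounded below by $\frac U{2L}N^2-CN$, while the vacuum has energy zero. Hence ground states exist and lie in the finite-dimensional subspace $\{N\le CL\}$.

\begin{lem}\label{lem:moments}
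Let $L\ge3$, and let $\psi$ be a normalized ground state of the open or periodic chain. Then $\|a_x^p\psi\|^2\le C^p/p!$ for all $x$ and all $p\ge1$.
\end{lem}
\begin{proof}
We write $H$ for the Hamiltonian in question, $m_p=\max_x\|a_x^p\psi\|^2$ and $n^{(p)}=n(n-1)\cdots(n-p+1)$. Thus $\|a_x^p\psi\|^2=\ip{\psi,n_x^{(p)}\psi}$. The commutation relations give
\[
[H,a_x^p]=-p\Big(Un_x+\frac U2(p-1)-\mu\Big)a_x^p+Jp\sum_{y\sim x}a_x^{p-1}a_y ,
\]
where $y$ runs over the neighbors of $x$. Since $\psi$ is a ground state, $\ip{a_x^p\psi,[H,a_x^p]\psi}\ge0$. Hence
\begin{equation}\label{eq:pull}
\Big(\frac U2(p-1)-\mu\Big)\|a_x^p\psi\|\le|J|\sum_{y\sim x}\|a_x^{p-1}a_y\psi\| .
\end{equation}
Distinguishing the cases $n_y\le n_x$ and $n_y>n_x$, we see that
\[
n_x^{(p-1)}n_y\le n_x^{(p)}+(p-1)n_x^{(p-1)}+n_y^{(p)} .
\]
Thus $\|a_x^{p-1}a_y\psi\|^2\le2m_p+pm_{p-1}$. Inserting this into \eqref{eq:pull}, we find $p_0\ge2$, depending only on $J,U,\mu$, such that
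\begin{equation}\label{eq:rec}
m_p\le\frac Cp\,m_{p-1}\qquad\text{for }p\ge p_0 .
\end{equation}
For $j<p_0$ we have $n^{(j)}\le C\big(1+(n^{(p_0)})^{j/p_0}\big)$. Jensen's inequality then gives $m_j\le C(1+m_{p_0}^{j/p_0})$. Combined with \eqref{eq:rec} for $p=p_0$, this bounds $m_{p_0}$, and hence all $m_j$ with $j\le p_0$, uniformly in $L$. Iterating \eqref{eq:rec} completes the proof.
\end{proof}

\begin{lem}\label{lem:BHenergy}
The limit $e(\mu)=\lim_LE_L(\mu)/L$ exists, and $H_L(\mu)\ge Le(\mu)$ for all $L$ and $\mu$. For $L\ge3$, every normalized ground state $\psi$ of the open or periodic chain satisfies $\ip{\psi,H_L(\mu)\psi}\le Le(\mu)+C$.
\end{lem}
\begin{proof}
In a product of two ground states with definite particle numbers, the bond joining the two chains has expectation zero. Hence $E_{L+L'}\le E_L+E_{L'}$. This gives the existence of $e$ and the bound $Le\le E_L$.

By Lemma \ref{lem:moments}, each bond has an expectation of modulus at most $C$ in any ground state of either chain. Cutting an open chain of length $jL$ into $j$ pieces, we obtain $E_{jL}\ge jE_L-jC$, and therefore $E_L\le Le+C$. Finally, $H_L^{\rm per}-H_L$ is a single bond. So a ground state $\psi$ of the periodic chain satisfies
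\[
\ip{\psi,H_L\psi}\le\inf\sigma(H_L^{\rm per})+C\le E_L+2C .\qedhere
\]
\end{proof}

\subsection{Approximation by Spin Chains}\label{sec:truncation}

\begin{proof}[Proof of \eqref{eq:noBEC}]
It suffices to consider large $L$. Let $p=\lceil3\log L/\log\log L\rceil$, and let $\Pi$ be the projection onto the configurations with $n_x\le p$ for all $x$. By Lemma \ref{lem:moments} and Markov's inequality,
\[
\|(1-\Pi)\psi\|^2\le\frac1{p!}\sum_x\|a_x^p\psi\|^2\le\frac{LC^p}{(p!)^2}\le L^{-4},
\]
because $\log((p!)^2/C^p)=(6+o(1))\log L$. Thus $\psi'=\Pi\psi/\|\Pi\psi\|$ satisfies $\|\psi'-\psi\|\le2L^{-2}$. Both vectors lie in $\{N\le CL\}$. On this subspace, $\|H_L(\mu)\|\le CL^2$ and $\|L^{-1}\sum_xg_xa_x\|\le C$. It is therefore enough to prove \eqref{eq:noBEC} for $\psi'$. Moreover, by Lemma \ref{lem:BHenergy},
\begin{equation}\label{eq:low}
\ip{\psi',H_L(\mu)\psi'}\le Le(\mu)+C .
\end{equation}

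The range of $\Pi$ is the Hilbert space of a spin chain with local dimension $p+1$. On it, consider $H=\Pi H_L(\mu)\Pi$, $q_x=n_x$ and $A_x=\Pi a_x\Pi$. Let $k_x$ and $h_x$ be the on-site and hopping terms of $H$. Then (F1) holds with $r=1$, $\nu=-1$ and $M=Cp$.

Let $E_0=Le(\mu)$ and $N_0=L\rho$. Lemma \ref{lem:BHenergy} and \eqref{eq:parabola} give
\[
H-uN=\Pi H_L(\mu+u)\Pi\ge E_0-N_0u-\tfrac\chi2u^2L\qquad\text{for all }u\in\R .
\]
In view of \eqref{eq:low}, (F2) holds with $\eps=C/L$ for a suitable $C\ge1$, and $\psi'$ is $\eps$-low. Taking $u=1$ shows that $\omega(N)\le CL$ for all $1$-low states. Since $A_x^*A_x+A_xA_x^*\le2n_x+1$, (F3) holds with $\cB$ independent of $L$.

For large $L$ we have $\eps\le\eps_0$ and $M\le\log(1/\eps)$. As $A_x\psi'=a_x\psi'$, Theorem \ref{thm:finite} yields
\[
\Big\|\frac1L\sum_xg_xa_x\psi'\Big\|^2\le\frac{Cp}{\log L}\le\frac C{\log\log L}.\qedhere
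\]
\end{proof}

\appendix

\section{Concave Functions and Second Derivatives}

The first part of the following lemma is the one-dimensional case of Alexandrov's theorem \cite{A39}, together with a simple consequence. The second part is a form of the Hardy--Littlewood maximal inequality.

\begin{lem}\label{lem:concave}
Let $f:\R\to\R$ be concave. For $\chi>0$, let $\mathscr G_\chi$ be the set of all $\mu$ for which there is $\rho$ with
\[
f(\mu+u)\ge f(\mu)-\rho u-\tfrac\chi2u^2\qquad\text{for all }u\in\R .
\]
\begin{enumerate}[label=\upshape(\roman*)]
\item For almost every $\mu$ there is $\rho$ with $f(\mu+u)=f(\mu)-\rho u+O(u^2)$ as $u\to0$. If $f(t)\ge-C(1+t^2)$ for all $t$, then each such $\mu$ belongs to $\mathscr G_\chi$ for some $\chi\ge1$, with the same $\rho$.
\item If $f$ has Lipschitz constant $b$, then $\R\setminus\mathscr G_\chi$ is contained in a set of measure at most $20b/\chi$.
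\end{enumerate}
\end{lem}
\begin{proof}
The right derivative of $f$ is monotone and hence differentiable almost everywhere. Integration gives the expansion in (i). The expansion provides the lower bound for small $|u|$, and the growth condition provides it for the remaining $u$.

For (ii), let $\varsigma=-f''$, which is a positive measure of mass at most $2b$. If $\varsigma([\mu-u,\mu+u])\le\chi u$ for all $u>0$, then $f$ is differentiable at $\mu$, and two integrations show that $\mu\in\mathscr G_\chi$. Every other point is the center of an interval $I$ with $|I|<2\varsigma(I)/\chi$. By Vitali's covering lemma, these points are covered by the fivefold enlargements of a disjoint family of such intervals.
\end{proof}

\section{Locality of the Dynamics}

We use the Lieb--Robinson bound \cite{LR72} in the form in which the velocity does not depend on the on-site terms, see \cite[Section 3]{NSY19}.

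\begin{lem}\label{lem:LR}
There are $C_0\ge r$ and $C$, depending only on $d$ and $r$, with the following property. Let $H=\sum_y(k_y+h_y)$ be defined on a finite subset of $\Z^d$. Assume that $k_y$ is selfadjoint and acts on the site $y$, and that $h_y$ is selfadjoint, supported in $Q_r(y)$ and satisfies $\|h_y\|\le3M$, where $M\ge1$. Let $\tau\ge1$ and $R\ge C_0M\tau$, and let $H^x$ be the sum of the terms with $Q_r(y)\subset Q_R(x)$. Then, for $B$ supported in $Q_r(x)$ and $|t|\le\tau$,
\[
\big\|\e^{\ii tH}B\,\e^{-\ii tH}-\e^{\ii tH^x}B\,\e^{-\ii tH^x}\big\|\le C\|B\|\e^{-\tau}.
\]
\end{lem}
\begin{proof}
The Lieb--Robinson bound states that, for $B'$ supported in a cube $Q_r(y)$,
\[
\|[\e^{\ii tH^x}B\,\e^{-\ii tH^x},B']\|\le C\|B\|\,\|B'\|\,\e^{C'M|t|-2|x-y|_\infty},
\]
with $C,C'$ depending only on $d$ and $r$. We apply Duhamel's formula to $H-H^x$. For large $C_0$, the on-site terms of $H-H^x$ can be moved into $H^x$ in the interaction picture, where they leave all supports unchanged. More precisely, the terms $k_y$ with $y\notin Q_R(x)$ commute with the evolution of $B$ under $H^x$. Adding to $H^x$ the omitted $k_y$ with $y\in Q_R(x)$ changes this evolution only through the terms $h_z$ whose supports meet these sites. Hence we may compare both dynamics with the one generated by $H^{x,-}+\sum_yk_y$, where $H^{x,-}$ is the sum of the $h_z$ with $Q_r(z)\subset Q_{R-r}(x)$.

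Under this third dynamics, $B$ stays supported in $Q_{R-r}(x)$, and its evolution involves only the $k_y$ with $y\in Q_{R-r}(x)$, all of which occur in $H^x$. It obeys the same Lieb--Robinson bound. In both comparisons, only $CR^{d-1}$ terms $h_z$ contribute to Duhamel's formula, and they satisfy $|x-z|_\infty\ge R-2r$. The difference is therefore at most
\[
C\|B\|\,R^{d-1}M\tau\,\e^{C'M\tau-2R},
\]
which is bounded by $C\|B\|\e^{-\tau}$ if $C_0$ is large enough.
\end{proof}

\begin{thebibliography}{WKL24}
\footnotesize

\bibitem[Ale39]{A39} A.~D. Alexandrov. Almost everywhere existence of the second differential of a convex function and some properties of convex surfaces connected with it. \emph{Uchenye Zapiski Leningrad State Univ. Math. Ser.} 6:3--35, 1939.

\bibitem[BFM14]{BFM14} G.~Benfatto, P.~Falco and V.~Mastropietro. Universality of one-dimensional Fermi systems, I. Response functions and critical exponents. \emph{Commun. Math. Phys.} 330:153--215, 2014.

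\bibitem[BR97]{BR97} O.~Bratteli and D.~W. Robinson. \emph{Operator Algebras and Quantum Statistical Mechanics 2}. Second edition, Springer, 1997.

\bibitem[Col73]{C73} S.~Coleman. There are no Goldstone bosons in two dimensions. \emph{Commun. Math. Phys.} 31:259--264, 1973.

\bibitem[GN64]{GN64} J.~Gavoret and P.~Nozi\`eres. Structure of the perturbation expansion for the Bose liquid at zero temperature. \emph{Ann. Phys.} 28:349--399, 1964.

\bibitem[Hal81]{H81} F.~D.~M. Haldane. Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids. \emph{Phys. Rev. Lett.} 47:1840--1843, 1981.

\bibitem[HHS23]{HHS24} D.~Hasler, B.~Hinrichs and O.~Siebert. Non-Fock ground states in the translation-invariant Nelson model revisited non-perturbatively. arXiv preprint, 2023.

\bibitem[HK06]{HK06} M.~B. Hastings and T.~Koma. Spectral gap and exponential decay of correlations. \emph{Commun. Math. Phys.} 265:781--804, 2006.

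\bibitem[Hoh67]{H67} P.~C. Hohenberg. Existence of long-range order in one and two dimensions. \emph{Phys. Rev.} 158:383--386, 1967.

\bibitem[HS22]{HS22} D.~Hasler and O.~Siebert. Ground states for infrared renormalized translation-invariant non-relativistic QED. arXiv preprint, 2022.

\bibitem[KS21]{KS21} T.~Kuwahara and K.~Saito. Lieb--Robinson bound and almost-linear light cone in interacting boson systems. \emph{Phys. Rev. Lett.} 127:070403, 2021.

\bibitem[KT94]{KT94} T.~Koma and H.~Tasaki. Symmetry breaking and finite-size effects in quantum many-body systems. \emph{J. Stat. Phys.} 76:745--803, 1994.

\bibitem[Len64]{L64} A.~Lenard. Momentum distribution in the ground state of the one-dimensional system of impenetrable bosons. \emph{J. Math. Phys.} 5:930--943, 1964.

\bibitem[LPW81]{LPW81} L.~Landau, J.~F. Perez and W.~F. Wreszinski. Energy gap, clustering, and the Goldstone theorem in statistical mechanics. \emph{J. Stat. Phys.} 26:755--766, 1981.

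\bibitem[LR72]{LR72} E.~H. Lieb and D.~W. Robinson. The finite group velocity of quantum spin systems. \emph{Commun. Math. Phys.} 28:251--257, 1972.

\bibitem[Mom96]{M96} T.~Momoi. Quantum fluctuations in quantum lattice systems with continuous symmetry. \emph{J. Stat. Phys.} 85:193--210, 1996.

\bibitem[MW66]{MW66} N.~D. Mermin and H.~Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. \emph{Phys. Rev. Lett.} 17:1133--1136, 1966.

\bibitem[Nah25]{N25} A.~Nahum. Continuous symmetry breaking in 1D spin chains and 1+1D field theory. arXiv preprint, 2025.

\bibitem[NSY19]{NSY19} B.~Nachtergaele, R.~Sims and A.~Young. Quasi-locality bounds for quantum lattice systems. I. Lieb--Robinson bounds, quasi-local maps, and spectral flow automorphisms. \emph{J. Math. Phys.} 60:061101, 2019.

\bibitem[PS91]{PS91} L.~Pitaevskii and S.~Stringari. Uncertainty principle, quantum fluctuations, and broken symmetries. \emph{J. Low Temp. Phys.} 85:377--388, 1991.

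\bibitem[Sha92]{S92} B.~S. Shastry. Bounds for correlation functions of the Heisenberg antiferromagnet. \emph{J. Phys. A} 25:L249--L253, 1992.

\bibitem[WKL24]{WKL24} H.~Watanabe, H.~Katsura and J.~Y. Lee. Critical spontaneous breaking of U(1) symmetry at zero temperature in one dimension. \emph{Phys. Rev. Lett.} 133:176001, 2024.

\end{thebibliography}

\end{document}
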